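\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\tb}{\operatorname{tb}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{All transverse representatives of a 3-braid knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine every transverse knot in the standard contact $3$-sphere whose knot type has braid index three. Besides the closed $3$-braids and their stabilizations, each knot type has finitely many further representatives, given by explicit braids indexed by paths in the Farey graph. They do not destabilize, and their self-linking numbers can be arbitrarily far from maximal. A single stabilization makes each of them standard.
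\end{abstract}

\maketitle

\section{Introduction}

Two methods account for most classification results about transverse knots in the standard contact $S^3$. One is convex surface theory. It has produced complete lists of representatives for torus knots and the figure eight knot \cite{EH1}, for twist knots \cite{ENV} and for many cables \cite{EH3,ELT}, as well as the theorem of Etnyre and Honda \cite{EH2} which reduces a composite knot to its prime summands. The other is the theory of closed braids and rectangular diagrams, which is better at telling two given representatives apart, and now does so by an algorithm \cite{DP2}. An early success of this method came in braid index three. Birman and Menasco classified these knots topologically \cite{BM1}, found among them knot types which are not transversely simple \cite{BM3}, and described when two closed $3$-braids are transversely isotopic \cite{BM4}. However, a knot type of braid index three also has transverse representatives which are not closed $3$-braids, and these need not be stabilizations. Chongchitmate and Ng \cite{CN} found a representative of the Perko knot which does not destabilize although its self-linking number is not maximal.

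In this paper we find all the transverse representatives of every knot type of braid index three (Theorem~\ref{main}). The example of Chongchitmate and Ng turns out to belong to a large explicit family, and there is nothing else. This answers, for these knots, two questions raised in \cite{EH2}. The first is how many stabilizations it takes to make two representatives with the same classical invariants isotopic. In general there is no bound \cite{EH2,ELT}. For transverse knots in a knot type of braid index three, or in a connected sum of such types, we show that one stabilization is enough. The second question is whether fibered knots are transversely simple. This fails in general \cite{EH3}, and we obtain an arithmetic criterion which decides simplicity for every knot of braid index three, fibered or not. For instance $10_{123}$ is transversely simple and $8_{18}$ is not, and there are alternating fibered knots with non-destabilizable representatives at arbitrarily many self-linking numbers.

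The proof uses both methods. To list the representatives we make the braid {\em axis} Legendrian, maximize its Thurston--Bennequin invariant, and follow a convex disk once around the braid. This is modeled on the treatment of the figure eight knot in \cite{EH1}, and uses the isotopy discretization of Colin, Giroux and Honda \cite{Co,Gi,Ho2}. The key observation is that a nontrivial bypass on the disk requires four strands. To show that the knots on the list do not destabilize we use the commutation theorem of Dynnikov and Prasolov \cite{DP1,DP2}, which turns the problem into one about exchange moves. We rule these out by an argument about arcs, in the spirit of the nesting arguments of Masur and Minsky \cite{MM}.

Section~\ref{background} fixes notation and states the results we quote. The main theorem is stated in Section~\ref{statement} and applied in Section~\ref{appl}. The two halves of the argument occupy Sections~\ref{technical} and~\ref{exchange}, and they are put together in Section~\ref{proofs}.

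\section{Background and notation}\label{background}

We take for granted the basics of convex surfaces and bypasses, as in \cite{Ho1,EH1}. Knots are oriented, contact structures are cooriented, and transverse means positively transverse. On $S^3\subset\mathbb C^2$, with $z_j=r_je^{i\theta_j}$, we put
\[\alpha_\pm=r_1^2\,d\theta_1\pm r_2^2\,d\theta_2 .\]
The standard contact structure is $\ker\alpha_+$. We write $S(T)$ for the stabilization of a transverse knot $T$, so that $\slk(S(T))=\slk(T)-2$. A knot type is {\em transversely simple} if its transverse representatives are determined by $\slk$.

The closure of a braid $\beta\in B_n$ is a transverse link $T_\beta$, and $\slk(T_\beta)$ is the exponent sum of $\beta$ minus $n$. The half twist in $B_n$ is $\Delta_n$. An {\em exchange move} replaces $P\sigma_{n-1}Q\sigma_{n-1}^{-1}$ by $P\sigma_{n-1}^{-1}Q\sigma_{n-1}$, where $P,Q\in B_{n-1}$. A positive or negative {\em flype} replaces the $3$-braid $\sigma_1^u\sigma_2^v\sigma_1^w\sigma_2^{\pm1}$ by $\sigma_1^w\sigma_2^v\sigma_1^u\sigma_2^{\pm1}$.

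It will be convenient to fix a knot $K\subset S^3$ and to vary the contact structure. A {\em positive structure} is a tight positive contact structure on $S^3$ transverse to $K$, up to deformation through such contact structures. By Eliashberg's theorems \cite{El1}, transverse knots in the knot type of $K$ are the same thing as positive structures modulo orientation-preserving diffeomorphisms of $(S^3,K)$. Stabilization is realized by a small isotopy of $K$, so it acts on positive structures. {\em Negative structures} are defined in the same way after reversing the orientation of $S^3$.

An {\em axis} for $K$ is the binding $A$ of an open book with disk pages positively transverse to $K$. It determines a braid up to conjugacy. It also determines a positive structure $\xi_A^+$ and a negative structure $\xi_A^-$. Each is represented by any contact form of the appropriate sign which is positive on $K$ and whose Reeb field is tangent to $A$ and positively transverse to the pages. (The usual interpolation between two such forms stays positive on $K$.) These data depend only on the isotopy class of $A$ in $S^3\setminus K$. A negative Markov stabilization of the braid stabilizes $\xi_A^+$ and preserves $\xi_A^-$, and a positive one does the opposite.

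\begin{thm}[Dynnikov--Prasolov]\label{DP}
If two axes $A$ and $B$ satisfy $\xi_A^+=\xi_B^+$ and $\xi_A^-=\xi_B^-$, then their braids are related by conjugations and exchange moves.
\end{thm}

This is stated for rectangular diagrams in \cite[Theorem~1.2 and Section~4]{DP2}; see also \cite{DP1,DS}. The statement there is that two diagrams are related by exchange moves whenever one isotopy class of homeomorphisms between their knots is realized by Legendrian isotopies for both $\ker\alpha_+$ and $\ker\alpha_-$. We recall the translation. Braids modulo conjugation and exchange are rectangular diagrams modulo exchange moves and two of the four oriented types of stabilization \cite{NT}. Each of these two types preserves one of the two Legendrian knots of a diagram, and stabilizes the other in the way that preserves its transverse push-off. After enough such stabilizations a given transverse isotopy is approximated by a Legendrian one \cite{EFM}. Doing this for each sign in turn gives Theorem~\ref{DP}.

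A convex surface which meets $K$ is {\em marked} if it has an invariant neighborhood in which $K$ consists of vertical lines. The points of intersection are the {\em marked points}. They lie in the positive or negative region according to their sign. Hamiltonian isotopies of these regions lift to invariant contact isotopies, so Giroux flexibility and Legendrian realization can be applied without moving the marked points. We will use two further standard facts.
\begin{itemize}
\item[(C1)] Let $\nu(A)$ be a standard neighborhood of a Legendrian knot, and let $D$ be a convex Seifert surface bounded by a ruling curve, with at least two dividing arcs. If one of these arcs is boundary-parallel, there is a bypass near the half-disk that it cuts off, and this bypass destabilizes $A$ \cite{Ho1,EH1}.
\item[(C2)] A tight contact structure on $F\times[0,1]$ which is invariant near $\partial F\times[0,1]$, and for which $F\times\{0,1\}$ is convex with Legendrian boundary, is isotopic rel boundary to a finite stack of bypass attachments \cite{Ho2}.
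\end{itemize}

\section{The main theorem}\label{statement}

For integers $a_1,\dots,a_k$ and $d\equiv k\pmod 2$, put
\[ [a_1,\dots,a_k]_d=\sigma_1^{a_1}\sigma_2^{a_2}\sigma_1^{a_3}\sigma_2^{a_4}\cdots\Delta_3^{d}\in B_3 .\]
Its conjugacy class is unchanged by cyclic permutation of the $a_i$. If it is conjugate to $\beta$ and $|a_i|\ge2$ for all $i$, we call it a {\em reduced expression} for $\beta$, of {\em length} $k$ and {\em power} $d$. Let $\cA(\beta)$ be the set of cyclic sequences $a=(a_1,\dots,a_k)$ such that $[a]_{-1}$ is a reduced expression for $\beta$. These sequences have odd length. For a sequence of odd length $k$ we set $N=(k+3)/2$ and define
\begin{equation}\label{gamma}
\gamma_a=\Delta_N^{-4}\prod_{j=1}^{k}\left(\sigma_1^{\,a_{2j}+2}\sigma_2\sigma_3\cdots\sigma_{N-1}\right)\in B_N,
\end{equation}
where the indices $2j$ are read modulo $k$. We abbreviate $T_{\gamma_a}$ to $T_a$.

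The braid $[a_1]_{-1}$ is conjugate to $\sigma_1^{a_1-2}\sigma_2^{-1}$, so length one does not occur in braid index three. When $k=3$, the braid $\gamma_a$ is conjugate to $[a_3,a_2,a_1]_{-1}$, which is the negative flype of $[a_1,a_2,a_3]_{-1}$.

\begin{thm}\label{main}
Let $\cK$ be a knot type of braid index three, and let $\beta$ be any $3$-braid representing it. Then $\cA(\beta)$ is finite, and the following hold.
\begin{enumerate}
\item The non-destabilizable transverse knots of type $\cK$ are exactly $T_\beta$ and the knots $T_a$ with $a\in\cA(\beta)$.
\item If $a\in\cA(\beta)$ has length $k$, then
\[\slk(T_a)=\slk(T_\beta)-(k-3)\quad\text{and}\quad S(T_a)=S^{(k-1)/2}(T_\beta).\]
\item If $a,a'\in\cA(\beta)$ have the same length $k\ge5$, then $T_a=T_{a'}$ if and only if $\gamma_a$ and $\gamma_{a'}$ are conjugate.
\end{enumerate}
\end{thm}

The only comparisons left over are between closed $3$-braids, and these were made by Birman and Menasco \cite{BM3,BM4}. So the theorem is a complete classification. It will be proved in Section~\ref{proofs}.

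The set $\cA(\beta)$ is easy to compute. The next lemma restates the description of minimal edge paths due to Floyd and Hatcher \cite{FH}.

\begin{lem}\label{ladder}
Let $\beta$ be a $3$-braid whose closure is a knot. If a nontrivial power of $\beta$ is central, then $\beta$ has no reduced expression. Otherwise $\beta$ is conjugate to some $[e_1,\dots,e_{2s}]_d$ in which the $e_i$ are nonzero and alternate in sign, and its reduced expressions are obtained as follows. Choose $I\subset\Z/2s$ containing no two neighbors, such that every $i$ with $|e_i|=1$ is in $I$ or next to an element of $I$. For each $i\in I$, with $\delta$ the sign of $e_i$, replace $e_i$ by $|e_i|-1$ copies of $-2\delta$ and subtract $\delta$ from both neighboring entries. The result has
\[\text{length }\ 2s+\sum_{i\in I}(|e_i|-2)\qquad\text{and power }\ d+\sum_{i\in I}e_i .\]
\end{lem}

\begin{proof}
The group $B_3$ acts on the Farey graph through $PSL_2(\Z)$. The generators fix the two ends of an edge, and $\Delta_3$ reverses this edge. Thus an expression for $\beta$ is a bi-infinite edge path translated by $\beta$, which turns through $a_i$ triangles at its $i$th vertex. The power is determined by the exponent sum. Every triangulated polygon has two ears, so a reduced path is embedded, and if it visits both ends of an edge then it traverses that edge. In particular $\beta$ must have infinite order in $PSL_2(\Z)$. Parabolic braids do not close to knots, so $\beta$ is hyperbolic, and it has an alternating expression \cite{Mu}.

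The triangles crossed by the axis of $\beta$ form a strip, made of fans with $|e_i|$ triangles. The alternating expression is the path through the pivots of these fans. Since edges separate the Farey graph, a reduced path stays in the strip. In each fan it either visits the pivot or follows the opposite side, and $I$ records the pivots which it omits. The conditions on $I$ say that this describes a path and that the path is reduced.
\end{proof}

\section{Applications}\label{appl}

We begin with the number of stabilizations.

\begin{cor}
Let $\cK$ be a connected sum of knot types of braid index at most three. If $T$ and $T'$ are transverse knots of type $\cK$ with $\slk(T)=\slk(T')$, then $S(T)=S(T')$.
\end{cor}

\begin{proof}
Knot types of braid index at most two are transversely simple \cite{El2,EH1}. Together with Theorem~\ref{main}, this shows that each summand has a representative $U_i$ such that every stabilized representative of that summand is of the form $S^j(U_i)$. Apply the main theorem of \cite{EH2} to a Legendrian approximation of $T$. It shows that $T$ is a connected sum of transverse representatives of the summands, and that stabilizations can be passed from one summand to another. By passing the stabilization of $S(T)$ through the summands in turn, we find that $S(T)=S^j(U_1\#\cdots\#U_n)$. Here $j$ depends only on $\slk(T)$.
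\end{proof}

\begin{cor}
The closure of a $3$-braid $\beta$, assumed to be a knot of braid index three, is transversely simple if and only if every $a\in\cA(\beta)$ has length three and has either two equal entries or an entry equal to $2$.
\end{cor}

\begin{proof}
By Theorem~\ref{main}, the knot type is simple if and only if $T_a=T_\beta$ for all $a\in\cA(\beta)$. This forces length three. In that case $T_a$ and $T_\beta$ differ by a negative flype. They are distinct exactly when the flype is nondegenerate and $\beta$ admits no positive flype \cite[Theorem~3]{BM4}. By a computation of Ko and Lee \cite{KL}, quoted in \cite[Lemma~1]{BM4}, this means that the $a_i$ are pairwise distinct and different from $2$.
\end{proof}

\begin{ex}
The positive Perko knot is the closure of $[1,-5]_4$. The only choice in Lemma~\ref{ladder} with power $-1$ is $I=\{2\}$, which gives $a=(3,2,2,2,2)$. So there are exactly two non-destabilizable representatives, with $\slk=5$ and $\slk=3$. The second must be the one found in \cite{CN}.
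\end{ex}

\begin{ex}
Let $\beta=(\sigma_1\sigma_2^{-1})^s$, with $s\ge2$ not divisible by $3$. Its closure is an alternating fibered knot, and $\slk(T_\beta)=-3$. Consecutive elements of $I$ must differ by $2$ or $3$. If the difference $3$ occurs $2q$ times, then the difference $2$ occurs $s-3q$ times and the length is $s+q$. For $q=0$ the power is $\pm s$. For $q\ge1$ the set $I$ consists of $2q$ nonempty blocks of alternating sign, among which $s-3q$ further elements can be distributed freely. So the power can be made $-1$ exactly when $s-3q$ is positive and odd. The self-linking numbers of the non-destabilizable representatives are therefore $-3$ and
\[-(s+q),\qquad\text{where }1\le q<s/3\text{ and $s+q$ is odd}.\]
The knot is transversely simple only for $s=2$ and $s=5$, that is, for $4_1$ and $10_{123}$. The knot $8_{18}$, which is the case $s=4$, has exactly one exceptional representative. It has $\slk=-5$ and $a=(2,3,2,-2,-2)$.
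\end{ex}

There is also a consequence in which contact structures do not appear.

\begin{cor}\label{markov}
Let $\beta$ be a $3$-braid whose closure is a knot of braid index three, and let $\gamma$ be any braid with the same closure. After one positive and one negative stabilization, $\gamma$ can be reduced to $\beta$ by conjugations, exchange moves and destabilizations.
\end{cor}

We prove this at the end of Section~\ref{proofs}. Proposition~\ref{noexchange} below shows that the initial stabilizations cannot be omitted.

\begin{rmk}
We expect that distinct cyclic sequences of length at least five give nonconjugate braids in Theorem~\ref{main}(3), but we do not prove it. For Legendrian knots, the theorem gives only the classification up to stabilizations of one sign \cite{EFM}.
\end{rmk}

\section{The main technical result}\label{technical}

\begin{thm}\label{maintech}
Let $K$ be a knot of braid index three, let $A$ be an axis whose braid $\beta$ has three strands, and let $\xi$ be a positive structure. Then one of the following holds.
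\begin{enumerate}
\item $\xi=S^j\xi_A^+$ for some $j\ge0$.
\item There are $a\in\cA(\beta)$ and an axis $A'$ with braid $\gamma_a$ such that $\xi=\xi_{A'}^+$ and $\xi_{A'}^-=\xi_A^-$.
\end{enumerate}
In either case $S\xi$ satisfies {\rm(1)}.
\end{thm}

The proof takes up the rest of this section.

\step1 Let $B$ be a tight contact ball containing a transverse tangle $\tau$, such that $\partial B$ is a marked convex sphere. We say that $\tau$ is {\em straight} if its strands are simultaneously isotopic, rel endpoints, to disjoint arcs in $\partial B$ which cross the dividing set once each.

\begin{lem}\label{straight}
Fix the germ along $\partial B$ and the smooth type of a straight tangle. There is a tangle $\tau_0$ with these data such that any other is obtained from $\tau_0$ by stabilizing strands, up to contactomorphism rel boundary.
\end{lem}

\begin{proof}
A small loop around one of the arcs in $\partial B$ meets the dividing set twice. It bounds a disk in $B\setminus\tau$ which cuts off the corresponding strand. Make the loops Legendrian and the disks convex. By tightness each disk has a single dividing arc, so its characteristic foliation can be taken independent of $\tau$. The piece of $B$ containing no strand is unique by \cite{El1}. We may therefore assume that $\tau$ is one unknotted arc.

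Let $(B',\tau')$ be the round ball in $(\R^3,dz+r^2d\varphi)$ with its vertical diameter. After applying flexibility to $\partial B$, we can glue it to $(B,\tau)$ and obtain a transverse unknot $U$ in the tight $S^3$. This unknot determines $(B,\tau)$ rel boundary. Indeed, any two contact embeddings of $(B',\tau')$ in $(S^3,U)$ are isotopic, as one sees by shrinking them with the contact dilations and sliding them along $U$, and the isotopy extends to a contact isotopy of $(S^3,U)$. The lemma now follows because every transverse unknot is obtained by stabilizing the one with $\slk=-1$ \cite{El2}.
\end{proof}

We call $\tau_0$ {\em minimal}. Suppose that a strand of a straight tangle is the intersection of $B$ with a transverse unknot $U$. Then, by the Bennequin inequality,
\begin{equation}\label{test}
\text{that strand is stabilized at most $-(\slk(U)+1)/2$ times.}
\end{equation}

\step2 A {\em layer} is a tight ball $D\times[0,1]$ whose side is convex with vertical dividing curves, whose top and bottom are marked convex disks, and which contains three transverse strands forming a smooth braid. We describe this braid as a motion of three points in $D$. The positive regions of $D$ are called {\em rooms}. A layer is {\em elementary} if:
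\begin{itemize}
\item the top and bottom have the same dividing set, which is either one arc or two arcs bounding a negative band;
\item the points stay in their rooms, except that one of them may cross the band once.
\end{itemize}

\begin{lem}\label{elem}
The tangle in an elementary layer is straight.
\end{lem}

\begin{proof}
On the boundary sphere the rooms of the top are positive and the rooms of the bottom are negative. Motions inside rooms can be absorbed by moving endpoints, so we ignore them. The side is divided into vertical strips of alternating sign, each containing one endpoint of the dividing set of $D$. Thus each room adjoins two adjacent strips, one of each sign. A stationary strand is parallel to an arc which goes from its room in the bottom to the adjoining negative strip, crosses into the positive strip, and enters the top. At the two ends of the band, the strips adjoining a given room have opposite signs. We push a strand which crosses the band towards the end where the strip adjoining its initial room is negative. It then becomes an arc of the same kind.
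\end{proof}

\begin{lem}\label{layers}
Choose $A$ Legendrian for $\xi$, with $\tb(A)=-m$ maximal in its isotopy class in $S^3\setminus K$. Let $V$ be the complement of a standard neighborhood $\nu(A)$. Then $m\le2$, and $V$ is a cyclic union of elementary layers.
\end{lem}

\begin{proof}
Regard $K$ as the push-off of a Legendrian knot $L$. Then $L$ has a thin standard neighborhood $\nu(L)\subset V$ on which $\xi$ is $S^1$-invariant and in which $K$ is an orbit. The complement of $\nu(L)$ in $V$ fibers over the circle. The fiber is a disk with three holes, bounded by a longitude of $A$ and three meridians of $L$. Take these curves to be ruling curves, make a fiber convex, cut along it, and apply (C2). After filling in meridian disks of $\nu(L)$ we obtain a cyclic sequence of disjoint marked convex disks $D_i$. Each is obtained from the previous one by a bypass disjoint from $K$. Each has $m$ dividing arcs, no closed dividing curves, and three marked points, which lie in rooms. If $m=1$, then two parallel copies of $D_0$ cut $V$ into elementary layers. Suppose from now on that $m\ge2$.

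Call a half-disk cut off by a boundary-parallel dividing arc a {\em leaf}. By (C1) and the choice of $A$, every leaf of every $D_i$ contains a marked point. Hence both sides of every dividing arc contain a marked point.

We claim that no attaching arc meets three distinct dividing arcs. Suppose that one meets the arcs $p_1q_1$, $p_2q_2$ and $p_3q_3$, whose endpoints have the cyclic order $p_1,p_2,p_3,q_3,q_2,q_1$. With suitable labels, the bypass replaces them by $p_1p_2$, $q_1p_3$ and $q_2q_3$. Consider the half-disks cut off by the old arcs $p_1q_1$ and $p_3q_3$ and by the new arcs $p_1p_2$ and $q_2q_3$. They are disjoint outside a small neighborhood of the attaching arc, and each contains a marked point. This is impossible, since there are only three marked points.

Any other bypass on a disk either creates a closed dividing curve or preserves the isotopy class of the dividing set in the unmarked disk. So this isotopy class is constant, when the disks are identified by following the dividing curves of $\partial V$. Those curves have integer slope with respect to $A$, so following them once around $V$ rotates $\partial D_0$ by $1/m$ of a turn. The dividing set is therefore invariant under this rotation. It has a leaf, so it has $m$ leaves of the same sign. These leaves contain marked points, so they are rooms and $m\le3$. The negative region $R$ is a single disk meeting $\partial D_0$ in $m$ intervals.

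Now consider one bypass. The positive half of its attaching arc lies in a leaf, so it has both ends on the same dividing arc, and it cuts off a half-disk $H$ disjoint from the boundary. A neighborhood of the union of $R$ and the attaching arc is an annulus around $H$ which contains no marked points. The new negative region is a disk in this annulus joining the same $m$ intervals. It is determined up to isotopy by the room which contains $H$. So the effect of the bypass is either nothing, or to move the marked points of $H$ together across $R$ into another room. No room ever becomes empty. If $m=2$, at most one point moves, and the layer is elementary. If $m=3$, each room contains one point and no point moves. Then $K$ is parallel to a dividing curve of $\partial V$, and so it is unknotted, contrary to hypothesis.
\end{proof}

\step3 We next construct models in $(S^3,\ker\alpha_+)$. For $m=1,2$ let $X$ generate the circle action
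\[\phi_t(z_1,z_2)=(e^{it}z_1,e^{-imt}z_2).\]
It preserves $\alpha_\pm$, and $\alpha_\pm(X)=r_1^2\mp mr_2^2$. Choose $c>0$ so that the zero set $A_0$ of $f=z_1^m-c\bar z_2$ lies on the torus $r_1^2=mr_2^2$. Then $A_0$ is an orbit, and it is a Legendrian unknot with $\tb=-m$. The function $\theta=\arg f$ increases along $X$ and defines an open book with binding $A_0$ and disk pages. The pages are convex. Each has $m$ rooms, which surround its intersections with the circle $C=\{z_2=0\}$. We adjust the pages near $A_0$ so that they meet the boundary of an invariant standard neighborhood in ruling curves. Put $A'=\{z_1=0\}$.

If $m=1$, then $A_0$ is isotopic to $A'$ away from $C$. The model knots in this case are the closed $3$-braids near $C$, and for them $\ker\alpha_+$ represents $\xi^+_{A_0}$.

Let $m=2$. For small $\eta\ge0$ consider the arc
\[\ell_\eta(s)=\bigl(\cos s+i\eta\sin s,\ -\sqrt{1-\eta^2}\,\sin s\bigr),\qquad 0\le s\le\pi .\]
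It joins two opposite points of $C$ and satisfies $\alpha_\pm(\ell_\eta')=\eta$. The Legendrian arc $\ell_0$ lies in the page $\theta=0$ and crosses the band once. For $\eta>0$, the angle $\theta_1$ increases by $\pi$ along $\ell_\eta$. The images of $\ell_\eta$ under the circle action will be called {\em rungs}.

Let $a$ be any sequence of odd length $k\ge3$, and put $\tau_i=i\pi(k+1)/k$. Modulo $2\pi$ these numbers are the multiples of $2\pi/k$. Let rung $i$ be $\phi_{\tau_i}(\ell_\eta)$. Let $J_i$ be the arc $\tau_i-\pi/k\le\theta_1\le\tau_i$ of $C$, which runs from the end of rung $i-1$ to the start of rung $i$. Take the union of $C$, the $k$ rungs, and a second copy of each $J_i$. Push this copy off $C$ towards the two rungs that it joins, using the framing given by $\phi_t$. Then insert $a_i$ half twists between the two copies of $J_i$ and smooth the corners. Call the result $K_a$. Both $\alpha_+$ and $\alpha_-$ are positive on it.

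\begin{lem}\label{model}
Up to isotopy, $A_0$ and $A'$ are axes for $K_a$, with braids $[a]_{-1}$ and $\gamma_a$. Moreover $\ker\alpha_+$ represents $\xi_{A'}^+$, and $\ker\alpha_-$ represents both $\xi_{A'}^-$ and $\xi_{A_0}^-$.
\end{lem}

\begin{proof}
The angle $\theta_1$ increases along $K_a$, so $A'$ is an axis and $\ker\alpha_\pm$ represents $\xi_{A'}^\pm$. Deform the rungs through the arcs $\phi_{\delta s}(\ell_\eta(s))$, where $\delta,\eta\ge0$ are small and not both zero, until $\eta=0$. The form $\alpha_-$ stays positive on them, and at the end $\theta$ increases along the knot. Since $X$ is the Reeb field of $\alpha_-/\alpha_-(X)$, the structure $\ker\alpha_-$ also represents $\xi^-_{A_0}$.

Identify the pages of $\theta$ by the flow. Two points in one room make $a_1$ half twists, one of them crosses the band, it makes $a_2$ half twists with the third point, and so on. The return map of the flow is a rotation through an odd multiple of $\pi$. Two orbits near $C$ have linking number $-2$, so this rotation contributes $\Delta_3^{-1}$. The braid of $A_0$ is therefore $[a]_{-1}$.

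Put $M=(k+1)/2=N-1$. Since $2M\equiv1\pmod k$, we have $\tau_{2j}\equiv2\pi j/k$. So the doubled arcs occur along $C$ in the order $J_2,J_4,J_6,\dots$. Use $z_2$ as a coordinate on the pages of $\theta_1$. Then $C$ is the center, and rung $i$ is a point on the radius of argument $\pi-2\pi i/k$. Just before $J_{2j}$ the page meets the $M$ rungs numbered
\[2j-1\equiv 2(j-M),\quad 2(j-M+1),\quad\dots,\quad2(j-1),\]
which lie clockwise in this order. Along $J_{2j}$ the first of these points comes in to the center, makes $a_{2j}$ half twists with it, and leaves as rung $2j$. It is displaced clockwise by $2\pi/k$, and it passes no other point in doing so. Over one period the displacements add up to a clockwise rotation of the whole star by one step.

Let $\sigma_1$ be the half twist on one spoke of the star. The counterclockwise rotation by one step is the periodic braid $\varepsilon=\sigma_1^2\sigma_2\cdots\sigma_M$, and $\varepsilon^M=\Delta_N^2$. The braid of $A'$ is thus $\bigl(\prod_{j=1}^k\varepsilon^j\sigma_1^{a_{2j}}\varepsilon^{-j}\bigr)\varepsilon^{-1}$. This is conjugate to $\gamma_a$, because $\varepsilon^{k+1}=\Delta_N^4$.
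\end{proof}

Cut a model knot into two or more elementary layers, by pages near which it consists of orbit segments. Each strand in a layer can be completed, outside that layer, to a closed $1$-braid about $A'$. For $m=1$ we use an arc near $C$. For $m=2$ we use arcs near $C$, together with one rung if the strand does not already contain one. A closed $1$-braid has $\slk=-1$, so by \eqref{test} the tangles in these layers are minimal.

\step4 We now compare $K$ with the models.

\begin{claim}\label{match}
Suppose that $V$ is a cyclic union of elementary layers. Suppose that a knot $K_0$ in the model with the same $m$ is cut by pages into minimal elementary layers with the same motions. Then there is a contactomorphism of $S^3$ which takes $A$ to $A_0$, and takes $K$ to the result of stabilizing $K_0$ some number $j\ge0$ of times away from $A_0$.
\end{claim}

\begin{proof}
Since $\tb(A)=\tb(A_0)$, there is a contactomorphism $\nu(A)\to\nu(A_0)$ which respects the oriented Seifert longitudes and takes the boundaries of our disks to the boundaries of the pages. Extend it over the disks so as to match the dividing sets and the marked points. The motions agree, so it extends to a diffeomorphism of $S^3$ taking $K$ to $K_0$. By flexibility we may assume that it is contact near the disks. Now apply Lemmas~\ref{straight} and~\ref{elem} in each layer.
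\end{proof}

In particular, {\em if $A$ can be realized in $S^3\setminus K$ with $\tb=-1$, then {\rm(1)} holds.}

\begin{claim}\label{once}
Suppose that $K_a$ is a knot. After one stabilization of $K_a$, the axis $A_0$ can be realized in its complement with $\tb=-1$. If some $a_i=\pm1$, then no stabilization is needed.
\end{claim}

\begin{proof}
By (C1) it is enough to produce a page with an empty room. Take a layer containing no rung. Let the point which is alone in its room cross the band on a rung, wait, and return on another rung without winding around the other two points. In between, its room is empty. The new tangle is smoothly isotopic to the old one. With one more rung outside the layer, the new strand closes up to an unknot which is a closed $2$-braid about $A'$, and which therefore has $\slk\ge-3$. By Lemma~\ref{straight} and \eqref{test}, we have stabilized $K_a$ at most once.

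Now let $a_i=\pm1$. Up to isotopy, the motion along rung $i-1$, $J_i$ and rung $i$ is the following. One point crosses the band along an arc $C^1$-close to $\ell_0$, and later a different point crosses in the opposite direction along a {\em disjoint} arc $C^1$-close to $\ell_0$. In flow coordinates $\alpha_+=h\,dt+\lambda$, where $h$ vanishes exactly on the dividing set, and $\lambda$ vanishes along $\ell_0$ but not along the dividing set. Tilt the two arcs slightly, so that $\lambda$ is positive on them where they cross the dividing set. They then have transverse lifts which are $C^1$-close to translates of $\ell_0$, and we use these in place of the two rungs.

In a $1$-jet neighborhood of a Legendrian arc, the transverse graphs form a convex set. So the new arcs are transversely isotopic to rungs, the layers are still minimal, and by Claim~\ref{match} we may replace $K_a$ by the new knot. The two arcs have disjoint projections to the page. We can therefore slide them past each other by the flow, which is a transverse isotopy. After this the second crossing takes place first, and it empties a room.
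\end{proof}

\begin{proof}[Proof of Theorem~\ref{maintech}]
Choose $A$ as in Lemma~\ref{layers}. We have dealt with $m=1$, so let $m=2$. Among the decompositions of $V$ into elementary layers, take one in which the number $k$ of crossings of the band is least. The rooms always contain one and two points, each crossing interchanges these numbers, and going around $V$ interchanges the rooms. Hence $k$ is odd. Between two crossings the motion is a power of the half twist in the room with two points. So the whole motion is that of $[a]_{-1}$ for some sequence $a$. Since $K$ has braid index three, $k\ge3$.

A union of elementary layers with at most one crossing is elementary, so we may keep just one disk between consecutive crossings. No $a_i$ is zero, for then two consecutive crossings would cancel and $k$ would not be least. By Claim~\ref{match}, $K$ is obtained from $K_a$ by $j\ge0$ stabilizations, with $A$ corresponding to $A_0$. If $j\ge1$ or some $a_i=\pm1$, then Claim~\ref{once} contradicts the maximality of $\tb(A)$. So $j=0$ and $a\in\cA(\beta)$, and Lemma~\ref{model} gives (2). Finally, $S\xi$ satisfies (1) by Claim~\ref{once}.
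\end{proof}

\section{Exchange moves}\label{exchange}

\begin{prop}\label{noexchange}
Let $a$ have odd length $k\ge5$. Suppose that $|a_i|\ge2$ for all $i$ and that not every $a_i$ equals $-2$. Then no conjugate of $\gamma_a$ admits an exchange move or a destabilization.
\end{prop}

Put $M=(k+1)/2\ge3$ and $b_j=a_{2j}$ for $j\in\Z$. Let $B_N$ act on the left on a disk with one central puncture and $M$ punctures around it. As before, $\varepsilon$ is the rotation by one step and $\sigma_1$ is the half twist on a spoke. We call the direction in which both of them turn {\em positive}. Up to conjugacy, $\gamma_a$ is
\[\gamma=\Delta_N^{-4}g,\qquad\text{where}\quad g=\sigma_1^{b_0}\varepsilon\,\sigma_1^{b_1}\varepsilon\cdots\sigma_1^{b_{k-1}}\varepsilon .\]

\step1 A {\em ray} is an isotopy class of embedded arcs from the boundary to a puncture, with the initial point free to move. Two rays are {\em apart} if they have disjoint representatives, so in particular they end at different punctures. We shrink the boundary to a puncture $\infty$, choose a complete hyperbolic metric of finite area, and take all arcs to be geodesics. For a ray $c$, let $\hat c$ be the loop at $\infty$ which surrounds $c$ and its endpoint. Rays which are apart have disjoint loops.

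A {\em lift} of a ray is a representative up to isotopy with its initial point fixed at a base point of the boundary. Lifts are linearly ordered, in the positive direction, by the way they leave one another. This is the Nielsen--Thurston order (see \cite{SW}), and $B_N$ preserves it. We write $x+1$ for $\Delta_N^2(x)$. Then the lifts of a ray are the elements $x+n$ with $n\in\Z$, and they are unbounded in both directions.

Let $R_0$ be a lift of the radial ray to the outer end of the chosen spoke, and put $R_i=\varepsilon^i(R_0)$. Define $w_t$ for $t\in\Z$ by $w_0=1$ and $w_{t+1}=w_t\sigma_1^{b_t}\varepsilon$. We refer to $t$ as the {\em time}. Put
\[\rho_t=w_t(R_0),\qquad \zeta_t=w_t\sigma_1^{-1}(R_0),\]
and let $r_t$ and $z_t$ be the underlying rays. Then $g(\rho_t)=\rho_{t+k}$ and $g(\zeta_t)=\zeta_{t+k}$. Since $\sigma_1$ fixes $R_1,\dots,R_{M-1}$, we have $\rho_{t+i}=w_t(R_i)$ for $0\le i<M$. Hence
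\begin{equation}\label{order}
\rho_{t+M-1}-1<\zeta_t<\rho_t<\rho_{t+1}<\dots<\rho_{t+M-1}.
\end{equation}
Cutting along $r_t,\dots,r_{t+M-1}$ gives an ideal polygon $P_t$ with one interior puncture, its {\em center}. The ray $z_t$ runs in $P_t$ to the center, from the vertex between $r_{t+M-1}$ and $r_t$.

Cutting only along $r_{t+1},\dots,r_{t+M-1}$ gives a polygon $\Pi_t$ with two interior punctures, which are joined by an arc $e$. The lifts $\mu_s=w_t\sigma_1^s(R_0)$ increase with $s$. Their rays lie in $\Pi_t$ and start at the same vertex, which we call the {\em base}. We have
\begin{equation}\label{mu}
\zeta_t=\mu_{-1},\qquad\rho_t=\mu_0,\qquad\rho_{t+M}-1=\mu_{b_t},\qquad\zeta_{t+1}=\mu_{b_t+1}.
\end{equation}

\step2 Fix $t$ and put $b=|b_t|$. The annulus $\Pi_t\setminus e$ is covered by a strip. Parametrize its outer edge by $\R$, so that the base lifts to $\Z$. We use the positive direction if $b_t>0$ and the opposite direction if $b_t<0$. On the inner edge, label the lifts of the two punctures $q_s$ $(s\in\Z)$ in the same direction, so that $r_t$ lifts to an arc from $0$ to $q_0$. The deck transformation takes $0$ to $1$ and $q_s$ to $q_{s+2}$. The ray $r_{t+M}$ lifts to an arc from $0$ to $q_b$.

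The polygon $P_t$ lies between the arcs $0q_0$ and $1q_2$, and its center is $q_1$. We call its side $0q_0$ the {\em front} at time $t$. The polygon $P_{t+1}$ lies between the arcs $0q_b$ and $1q_{b+2}$, and its center is $q_{b+1}$. We call its side $1q_{b+2}$ the {\em back} at time $t+1$. Thus at each time $t$ the front is a side of $r_t$ and the back is a side of $r_{t+M-1}$.

A ray $c$ {\em sees} a side of $P_t$ if the component of $P_t\setminus\hat c$ containing the center meets that side, or if $c$ runs in $P_t$ to the center from a vertex of that side. At time $t$ we say that $c$ is {\em old} if it does not see the front, {\em young} if it does not see the back, and {\em neutral} if it is neither old nor young. Reversing both time and the positive direction preserves the whole setting and interchanges old and young. We use this symmetry freely.

A {\em cut} of $c$ is a segment of $\hat c$ in $\Pi_t$ which separates the two punctures. It crosses $e$ once, and the other segments miss $e$. A cut lifts to disjoint arcs joining each interval $(q_s,q_{s+1})$ to a point $u_s\in\R$, where
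\[u_s\le u_{s+1},\qquad u_{s+2}=u_s+1 .\]
Disjoint cuts are parallel, so their intervals $[u_s,u_{s+1}]$ are nested for each $s$. If $u_0=u_1$, then $c$ runs in $P_t$ from that vertex to the center. We have:
\begin{align}
&\text{$c$ is old at time $t$}&&\iff\ \text{some cut has $u_0\ge0$ and $u_1>0$},\label{old}\\
&\text{$c$ is young at time $t+1$}&&\iff\ \text{some cut has $u_{b}<1$ and $u_{b+1}\le1$}.\label{young}
\end{align}
Indeed, a cut as in \eqref{old} separates the center from the front, and $c$ is then not the ray from $0$ to the center. Suppose that there is no such cut. If there is no cut at all, we reach the front by following $e$. Otherwise consider the cut nearest to the center. Either $u_0<0$, and we reach the front by following this cut, or $u_0=u_1=0$, and $c$ sees the front by definition. This proves \eqref{old}, and \eqref{young} is symmetric. Note also that
\begin{equation}\label{dead}
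\text{a cut with $u_b\ge1$ and $u_{b+1}>1$ makes $c$ old at time $t+1$,}
\end{equation}
since it separates the center of $P_{t+1}$ from every side except the back.

\begin{lem}\label{age}
Let $c$ be a ray.
\begin{enumerate}
\item[(a)] If $c$ is old at time $t$, it is old at all later times. If it is young at time $t$, it is young at all earlier times.
\item[(b)] If $c$ is old at time $t$, and $c'$ is apart from $c$, then $c'$ is not young at time $t+1$.
\item[(c)] The ray $c$ is not young at all times, and it is not old at all times.
\item[(d)] If $c$ has a lift in $(\zeta_t,\rho_t]$, it is old at time $t$. If it has a lift in $[\rho_{t+M-1}-1,\zeta_t)$, it is young at time $t$.
\item[(e)] Suppose that $c$ is not old at time $t$, is not young at time $t+1$, and has a lift $x$ with $\zeta_t\le x<\zeta_{t+1}$. Then $c$ is young at time $t$ and old at time $t+1$.
\item[(f)] Suppose that $c$ is neutral on an interval of at least $M$ consecutive times. Then $\zeta_t$ is constant on this interval, and it is a lift of $c$.
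\end{enumerate}
\end{lem}

\begin{proof}
(a) Since $b\ge2$, a cut as in \eqref{old} satisfies the hypothesis of \eqref{dead}.

(b) Otherwise $c$ has a cut with $u_0\ge0$ and $u_1>0$, and by \eqref{young} the ray $c'$ has a cut with $u_0'<0$ and $u_1'\le0$. These intervals are not nested.

(c) Suppose that $c$ is young at time $t+1$. We show that $\hat c$ meets $r_{t+M}$ fewer times than it meets $r_t$. Segments which are not cuts are fixed by the half twist on $e$, and so contribute equally. Passing from the arc $0q_s$ to the arc $0q_{s+1}$ changes the number of intersections with a cut by the sign of $u_s$. So a cut contributes a total change of $\sum_{s=0}^{b-1}\operatorname{sign}u_s$. By \eqref{young} some cut has $u_{b-2}<0$ and $u_{b-1}\le0$, and its contribution is negative. By nesting, every other cut has $u_{b-2}<0$ or $u_{b-1}\le0$, and its contribution is not positive. Thus the number of intersections of $\hat c$ with $r_t\cup\dots\cup r_{t+M-1}$ drops when $t$ increases by one. This cannot continue forever.

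(d) In the first case, either $c=r_t$ or $c$ leaves $\infty$ inside the triangle bounded by $z_t$, $r_t$ and $e$. So $c$ has a cut which starts at the base and misses $r_t$. This cut separates the center from both sides of $r_t$. Also $c$ does not run in $P_t$ to the center, since it would then be $z_t$.

(e) By \eqref{mu}, the inequality $\zeta_t<\zeta_{t+1}$ forces $b_t>0$. Then $z_t$ has the cut $u_0=u_1=1$, so it is old at time $t$. From this and (d) we get $\mu_0<x<\mu_b$. Hence $c$ has a cut with $u_s=0$ for some $s$ with $0\le s<b$. As $c$ is not old at time $t$, there are two possibilities. If $u_0<0$ and $u_1\le0$, then $c$ sees only the front. If $u_0=u_1=0$, then it sees only the front and a side of $r_{t+1}$. Since $M\ge3$, neither of these is the back. So $c$ is young at time $t$, and by symmetry it is old at time $t+1$.

(f) Let $c$ be neutral at the times $s,\dots,s+M-1$, and suppose that $c\ne z_t$ at each of them. Take the lift with $\zeta_s<x<\zeta_s+1$. Applying (d) to $x-1$ gives $x<\rho_{s+M-1}$. By (e) and induction, $x>\zeta_{s+M-1}$. Then (d) says that $c$ is old at time $s+M-1$, a contradiction.

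So $c=z_t$ at some time $t$ in the interval. If $b_t>0$, we saw that $z_t$ is old at time $t$. If $b_t\le-3$, it has the cut $u_0=u_1=0$, and it is old at time $t+1$ by \eqref{dead}. So if $t+1$ is also in the interval, then $b_t=-2$, and $\zeta_{t+1}=\zeta_t$ by \eqref{mu}. The same argument applies backwards in time.
\end{proof}

By \eqref{mu}, we have $\zeta_t=\zeta_{t+1}$ only when $b_t=-2$. The sequence $b_t$ is periodic and not always $-2$, so by (f) no ray is neutral at all large times. It follows from (a) and (c) that each ray $c$ has a first time $o(c)$ at which it is old.

\step3 We can now rule out exchange moves.

\begin{proof}[Proof of Proposition~\ref{noexchange}]
Suppose that a conjugate of $\gamma$ has the form $P\sigma_{N-1}Q\sigma_{N-1}^{-1}$ or $P\sigma_{N-1}^{\pm1}$, with $P,Q\in B_{N-1}$. The braid $P$ fixes the lifts of the straight ray $c$ to the last puncture. The braid $\sigma_{N-1}Q\sigma_{N-1}^{-1}$ fixes the lifts of $\sigma_{N-1}(c)$, and $\sigma_{N-1}$ fixes the lifts of the straight ray to the first puncture. Both of these rays are apart from $c$. So in either case $\gamma=VU$, where $U$ and $V$ fix the lifts of two rays $c_0$ and $c_1$ which are apart.

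Choose lifts with $x_0<x_1<x_0+1$. For $n\ge0$ define
\[c_{n+2}=\gamma(c_n),\qquad x_{n+2}=\gamma(x_n)+1=g(x_n)-1 .\]
Then $c_2=V(c_0)$ is apart from $c_1$, and $x_2=V(x_0+1)>V(x_1)=x_1$. So consecutive rays $c_n$ are apart, and the sequence $x_n$ is increasing. Put $t_n=\max\{o(c_0),\dots,o(c_n)\}$. Since $o(c_{n+2})=o(c_n)+k$, we have $t_{n+2}=t_n+k$ for $n\ge1$.

Add an integer to all the $x_n$ so that $x_1\ge\zeta_{t_1}$. For $n=2i+1$, the inequality $x_n\ge\zeta_{t_n}$ is equivalent to $x_1-i\ge\zeta_{t_1}$, and this fails for large $i$. So there is an $n$ with
\[\zeta_{t_n}\le x_n<x_{n+1}<\zeta_{t_{n+1}}.\]
In particular $t_n<t_{n+1}=o(c_{n+1})$, and there is a time $t$ with $t_n\le t<o(c_{n+1})$ and $\zeta_t\le x_{n+1}<\zeta_{t+1}$. By \eqref{order},
\begin{equation}\label{first}
\text{$c_{n+1}$ has a lift in the interval $(\rho_{t+M-1}-1,\ \rho_{t+1})$.}
\end{equation}

The ray $c_n$ is old at time $t$, so by (b) the ray $c_{n+1}$ is not young at time $t+1$. By (e), then, $c_{n+1}$ is young at time $t$ and old at time $t+1$. Applying (b) twice more, we find that $c_n$ is not old at time $t-1$ and that $c_{n+2}$ is not young at time $t+2$. The latter means that $c_n$ is not young at time $t+2-k$. Hence $c_n$ is neutral at the times $t+2-k,\dots,t-1$. There are $k-2=2M-3\ge M$ of these, so by (f) the element $\zeta_{t+2-k}=\zeta_{t-1}$ is a lift of $c_n$.

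Shift the lifts once more, so that $x_n=\zeta_{t-1}$. Then $x_{n+2}+1=g(\zeta_{t+2-k})=\zeta_{t+2}$. Using \eqref{order} and $M\ge3$, we obtain
\[\rho_{t+1}\le\rho_{t+M-2}<\zeta_{t-1}+1<x_{n+1}+1<\zeta_{t+2}<\rho_{t+2}\le\rho_{t+M-1}.\]
Together with \eqref{first}, this gives two distinct lifts of $c_{n+1}$ strictly between $\rho_{t+M-1}-1$ and $\rho_{t+M-1}$, which is absurd.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proofs}

The set $\cA(\beta)$ is finite by Lemma~\ref{ladder}. For $a\in\cA(\beta)$, the knot $T_a$ has type $\cK$ by Lemma~\ref{model}. The exponent sums of $\beta$ and $\gamma_a$ are $\sum a_i-3$ and $\sum a_i-N$, which gives the formula for $\slk(T_a)$. The formula for $S(T_a)$ follows from Claims~\ref{match} and~\ref{once}. This proves (2). By Theorem~\ref{maintech}, every non-destabilizable representative is $T_\beta$ or some $T_a$. Three claims finish the proof. If all the $a_i$ were even, then $K_a$ would have two components. So Proposition~\ref{noexchange} applies to every $a\in\cA(\beta)$ of length at least five.

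\begin{claim}
The knots $T_\beta$ and $T_a$ do not destabilize.
\end{claim}

\begin{proof}
By Theorem~\ref{maintech} the number $\slk(T_\beta)$ is maximal. This takes care of $T_\beta$ and of the case $k=3$. Let $k\ge5$, and use the model $K_a$ with its axes $A_0$ and $A'$. If $T_a$ destabilizes, then $\xi_{A'}^+=S\xi$ for some $\xi$. Theorem~\ref{maintech} then gives $\xi_{A'}^+=S^j\xi_{A_0}^+$, where $j=(k-3)/2\ge1$. Also $\xi_{A'}^-=\xi_{A_0}^-$. By Theorem~\ref{DP}, the braid $\gamma_a$ is related by conjugations and exchange moves to a $j$-fold negative stabilization of $\beta$. This contradicts Proposition~\ref{noexchange}.
\end{proof}

\begin{claim}\label{noflype}
If $\beta$ has a reduced expression of length three and power $+1$, then $\cA(\beta)$ contains no sequence of length at least five.
\end{claim}

\begin{proof}
In the notation of Lemma~\ref{ladder}, let $I$ give the expression of length three, and suppose that $J$ gives one of length at least five and power $-1$. Writing $e_I=\sum_{i\in I}e_i$, we have $e_J=e_I-2$. Since $3=(2s-|I|)+\sum_I(|e_i|-1)$ and $|I|\le s$, we have $s\le3$.

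If $s=1$, then $I$ is a single index and $|e_I|=3$. So $|e_J-e_I|$ is zero or at least $3$.

If $s=2$, then the entries indexed by $J$ have a common sign, and the length condition reads $|e_J|\ge2|J|+1$. One possibility is that $I=\{i\}$ with $|e_i|=1$. Then $e_J=-3$ and $J=\{i+2\}$, but $i$ is neither in $J$ nor next to it. The other possibility is that $I=\{i,i+2\}$ with $|e_I|=3$. Then $e_I=-3$ and $e_J=-5$, which is less than the sum of all the negative entries.

If $s=3$, then $I$ consists of all the indices of one parity, and $e_I=\pm3$. The case $e_I=-3$ is excluded as before. So the positive entries all equal $1$, and $e_J=1$. If $J$ contains a negative entry, then it contains at most one positive entry, and $e_J\le0$. So $J$ is a single positive index. The other two positive indices are then neither in $J$ nor next to it.
\end{proof}

\begin{claim}
If $a,a'\in\cA(\beta)$ have length $k\ge5$ and $T_a=T_{a'}$, then $\gamma_a$ and $\gamma_{a'}$ are conjugate.
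\end{claim}

\begin{proof}
Identify the two models by a contactomorphism. We obtain a single knot with four axes $A$, $A'$, $B$ and $B'$, whose braids are $\beta$, $\gamma_a$, $\beta$ and $\gamma_{a'}$. They satisfy
\[\xi_{A'}^+=\xi_{B'}^+,\qquad\xi_{A'}^-=\xi_A^-,\qquad\xi_{B'}^-=\xi_B^-.\]
Reverse the orientation of $S^3$, and apply Theorem~\ref{maintech} to the axis $A$ and the structure $\xi_B^-$. This structure has the same self-linking number as $\xi_A^-$. So either $\xi_B^-=\xi_A^-$, or the mirror image of $\beta$ has a reduced expression of length three and power $-1$. The second alternative is excluded by Claim~\ref{noflype}. Hence $\xi_{A'}^-=\xi_{B'}^-$. By Theorem~\ref{DP}, the braids $\gamma_a$ and $\gamma_{a'}$ are related by conjugations and exchange moves. By Proposition~\ref{noexchange} no exchange move can occur.
\end{proof}

Conjugate braids have transversely isotopic closures, so this completes the proof of Theorem~\ref{main}.

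\begin{proof}[Proof of Corollary~\ref{markov}]
Let $A$ be an axis with braid $\beta$, and let $B$ be an axis for the twice stabilized braid. Both $\xi_B^+$ and $\xi_B^-$ are stabilizations. By Theorem~\ref{maintech} and its mirror image, $\xi_B^\pm=S^{j_\pm}\xi_A^\pm$ for some $j_\pm\ge0$. These are also the structures of the braid obtained from $\beta$ by $j_+$ negative and $j_-$ positive stabilizations. Now apply Theorem~\ref{DP}.
\end{proof}

\end{document}
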